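\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\QK}{QK}
\DeclareMathOperator{\codim}{codim}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\st}{\operatorname{st}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
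\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[A categorification of quantum K-theory of $G/P$]
{Kodaira sheaves and a categorification of the quantum K-theory
of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/P$ be a flag manifold. We lift the $G$-equivariant quantum
K-product of $X$, in every degree, to an exact functor on the category of
homogeneous vector bundles which satisfy a universal form of Kodaira
vanishing. Products of $n$ factors become vector bundles over the moduli
space of stable $(n+1)$-pointed rational curves, with a factorization rule
along the boundary. As a consequence, the Demazure atoms shifted by $\rho$
give a new positive basis of the $G$-equivariant quantum K-ring, small or
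big. We also classify the coherent sheaves which satisfy the same
vanishing: up to a fixed twist, they are those which degenerate to direct
sums of dualizing sheaves of Schubert varieties. It follows that, in each
degree, a quantum product of two Schubert classes is represented by one
torsion-free sheaf on the projected Gromov--Witten variety, and that the
structure constants are, up to sign, the multiplicities in a degeneration
of this sheaf.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/P$, where $G$ is a semisimple, simply connected complex group and
$T\subset B\subset P$ are a maximal torus, a Borel subgroup and a parabolic
subgroup. The quantum K-theory ring of Givental and Lee \cite{G00,Lee}
deforms the Grothendieck ring $K(X)$, and it has equivariant versions
$\QK_T(X)$ and $\QK_G(X)$. We write $a\circ b=\sum_d q^d\,(a\circ b)_d$ for
its product, where $d\in H_2(X;\Z)$ is an effective degree, and we put
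$|d|=\int_d c_1(TX)$. The structure sheaves of the Schubert varieties
$Y(w)=\overline{B^-wP/P}$ give a basis $\{\cO^w\}$ of $K(X)$, with
structure constants
\[ \cO^u\circ\cO^v=\sum_{w,d}N_{u,v}^{w,d}\,q^d\,\cO^w . \]

Li and Mihalcea \cite{LM} studied the case when $d$ is the class of a line.
For $G/B$, and more generally for what they call $k$-free parabolic groups,
they showed that $(\cO^u\circ\cO^v)_d$ is the difference of the structure
sheaves of two projected Gromov--Witten varieties with rational
singularities. The signs of its coefficients then follow from a theorem of
Brion \cite{Br}. They expected a similar picture in higher degrees. The
signs are now known in general: after the minuscule case \cite{BCMP22},
Buch, Chaput, Mihalcea and Perrin \cite{BCMP26} proved that the
$N_{u,v}^{w,d}$ alternate for every $X$ and $d$, also $T$-equivariantly;
see \cite{Y} for another proof when $P=B$. In \cite{BCMP26} each constant
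is identified, up to sign, with the dimension of a cohomology group.

Our objective is to lift the multiplication itself. The evaluation maps
define it on derived categories (cf.~\cite{MR}), but there every class is
represented by a complex and positivity is lost. We find an exact category
of sheaves on which the product has no higher direct images, and which the
product preserves. This category is defined without reference to Schubert
varieties. Its non-equivariant part singles out the Schubert basis. Its
$G$-equivariant part singles out a second basis, and this gives a new
positivity theorem.

\subsection{Statement of results}
For a morphism $f:Z\to X$ and $g\in G$ we write $f_g=g\circ f$.

\begin{defn}\label{D:kod}
A coherent sheaf $\cE$ on $X$ is a \emph{Kodaira sheaf} if for every smooth
projective variety $Z$, every morphism $f:Z\to X$ and every ample line
bundle $A$ on $Z$,
\[ H^i(Z,\omega_Z\otimes A\otimes f_g^*\cE)=0
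   \quad\text{for all $i>0$ and general $g\in G$.} \]
A \emph{homogeneous Kodaira bundle} is a $G$-equivariant vector bundle with
this property.
\end{defn}

Nef line bundles are examples. Fix $n\ge2$ and let $\cM=\Mb_{0,n+1}(X,d)$
be the stack of stable maps, with markings $0,1,\dots,n$, evaluation maps
$\ev_i$ and stabilization map $\st:\cM\to\Mb_{0,n+1}$. Let $D\subset\cM$ be
the reduced divisor of maps having a node which separates the marking $0$
from all the others, and let $\omega$ be the relative dualizing sheaf of
$(\ev_0,\st):\cM\to X\times\Mb_{0,n+1}$. For $\cE_1,\dots,\cE_n$ in the
derived category $D^b(X)$ define
\begin{equation}\label{E:V}
\cV_d(\cE_1,\dots,\cE_n)=R(\ev_0,\st)_*\bigl(\omega(D)\otimes
 L\ev_1^*\cE_1\otimes^L\cdots\otimes^L L\ev_n^*\cE_n\bigr).
\end{equation}
Denote by $\cV_{d,t}$ its derived restriction to $X\times\{t\}$. For $n=2$
the space $\Mb_{0,3}$ is a point and we write $\cE_1*_d\cE_2$. The duality
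involution of K-theory is denoted by $a\mapsto a^\vee$.

\begin{thm}\label{T:main}
Let $\cE_1,\dots,\cE_n$ be homogeneous Kodaira bundles on $X$ and let $d$
be any degree.

(a) $\cV_d(\cE_1,\dots,\cE_n)$ is a vector bundle on $X\times\Mb_{0,n+1}$,
and its restriction to every $X\times\{t\}$ is a homogeneous Kodaira
bundle. In particular $\cV_d$ is exact in each variable on short exact
sequences of homogeneous Kodaira bundles.

(b) (Factorization) Let $J\subset I=\{1,\dots,n\}$ with $2\le|J|<n$. Over
the boundary divisor of $\Mb_{0,n+1}$ which separates $J$ from the other
markings, $\cV_d(\cE_I)$ has a filtration by equivariant subbundles with
quotients
\[ \cV_{d''}\bigl(\cV_{d'}(\cE_J),\,\cE_{I\setminus J}\bigr),
   \qquad d'+d''=d . \]

(c) For every $t$ there is an identity in $\QK_G(X)$:
\[ [\cE_1]^\vee\circ\cdots\circ[\cE_n]^\vee
   =\sum_d(-1)^{|d|}q^d\,[\cV_{d,t}(\cE_1,\dots,\cE_n)]^\vee . \]

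(d) If the $\cE_i$ are arbitrary Kodaira sheaves and $t\in\Mb_{0,n+1}$,
then $\cV_{d,t}(g_1^*\cE_1,\dots,g_n^*\cE_n)$ is a Kodaira sheaf for
general $(g_i)\in G^n$, and the identity in (c) holds in $\QK(X)$.
\end{thm}

Both the proof and the applications depend on a classification of Kodaira
sheaves. Put $\Omega^w=\omega_{Y(w)}\otimes\omega_X^{-1}$. We say that
$\cE$ \emph{degenerates} to $\cE'$ if they are joined by a finite sequence
of steps of the following kind: there is a coherent sheaf on $X\times\A^1$,
flat over $\A^1$, whose fibres over $t\ne0$ are $G$-translates of the first
sheaf and whose fibre over $0$ is the second. Given a weight $\mu$, write
$\mu=w\lambda$ with $\lambda$ dominant and $w$ of minimal length. Let
$\rho$ be the half-sum of the positive roots, and consider the $B$-module
\[ M_\mu=H^0\bigl(X_B(w),\,\omega_{X_B(w)}\otimes L_{\lambda+\rho}\bigr),
   \qquad X_B(w)=\overline{BwB/B}\subset G/B . \]

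\begin{thm}\label{T:class}
(a) A coherent sheaf on $X$ is a Kodaira sheaf if and only if it
degenerates to a direct sum of sheaves $\Omega^w$.

(b) The bundle $G\times^PM$ is a Kodaira sheaf if and only if $M$ has a
filtration by $B$-submodules whose quotients are among the modules $M_\mu$.
\end{thm}

The class of $M_\mu$ is $e^\rho A_\mu$, where $A_\mu$ is the Demazure atom
(see \S\ref{ss:Bmod} for conventions). Set
$\beta_\mu=(e^\rho A_\mu)^\vee$, and let $\Lambda_P$ be the set of weights
$\mu$ with $(\mu,\alpha^\vee)<0$ for all simple roots $\alpha$ of $P$.

\begin{cor}\label{C:basis}
The classes $\beta_\mu$, $\mu\in\Lambda_P$, form a $\Z$-basis of $K_G(X)$,
with $\beta_{-\rho}=1$. In $\QK_G(X)$,
\[ \beta_\mu\circ\beta_\nu
  =\sum_{\kappa,d}(-1)^{|d|}\,m_{\mu,\nu}^{\kappa,d}\,q^d\,\beta_\kappa
  \qquad\text{with } m_{\mu,\nu}^{\kappa,d}\in\Z_{\ge0}. \]
\end{cor}

For $X=G/B$ the number $|d|$ is even, so there are no signs at all. The
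corollary extends to the big quantum K-ring (Thm.~\ref{T:big}).

We return to Schubert classes. Let $w_0$ be the longest element of the Weyl
group, and consider the projected Gromov--Witten variety
\[ \Gamma_d(u,v)=\ev_0\bigl(\ev_1^{-1}(w_0Y(u))\cap\ev_2^{-1}(Y(v))\bigr)
   \subset X . \]
The next statement replaces, for all $X$ and $d$, the description found in
\cite{LM} for lines. It requires no hypothesis on the singularities of
$\Gamma_d(u,v)$ or on the fibres of $\ev_0$.

\begin{cor}\label{C:schubert}
The complex $\cN=(w_0^*\Omega^u)*_d\Omega^v$ is a torsion-free sheaf on
$\Gamma_d(u,v)$, possibly zero. It degenerates to
\[ \bigoplus_w(\Omega^w)^{\oplus a_w},\qquad
   a_w=(-1)^{\ell(u)+\ell(v)+\ell(w)+|d|}\,N_{u,v}^{w,d}. \]
In particular, either $(\cO^u\circ\cO^v)_d=0$ in $K(X)$, or its part of
lowest codimension is a nonzero integer multiple of the class of
$\Gamma_d(u,v)$.
\end{cor}

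Up to sign, this integer is the number of independent logarithmic top forms
on a general fibre of the evaluation map; see \S\ref{ss:schubertapp}.

We use several ideas from earlier work. The degeneration of the diagonal in
\S\ref{ss:diag} and the use of Kawamata--Viehweg vanishing are due to Brion
and to Brion and Lakshmibai \cite{Br,BL}. The semiample divisor in
Lemma~\ref{L:quasi} is the key construction of \cite{BCMP26}, where the
case of three markings appears. The non-negativity of the numbers $a_w$
above is the non-equivariant case of their theorem, and we do not claim it
as new. Part (b) of Thm.~\ref{T:main} is a filtered form of Givental's
proof of associativity \cite{G00}, and is modelled on the factorization of
conformal blocks \cite{TUY}. Part (b) of Thm.~\ref{T:class} rests on van
der Kallen's criterion for relative Schubert filtrations \cite{vdK}. For
$d=0$, Thm.~\ref{T:main} says that $M_\mu\otimes M_\nu$ is filtered by
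modules $M_\kappa$. This belongs with the conjectures of Polo \cite{Po} and
the theorem of Mathieu \cite{Ma} on tensor products of $B$-modules, and we
know no reference for it. The shift by $\rho$ is necessary, since the atoms
themselves do not multiply positively even for $\mathrm{SL}_2$.

Two things are not achieved here. Our degenerations are not
$T$-equivariant, so they do not lift the $T$-equivariant positivity of
\cite{BCMP26}. We also give no combinatorial rule for the constants. In the
ordinary cohomology of type $A$, Lam \cite{Lam} recently obtained such a
rule from a categorification by $B$-modules, and it is natural to ask
whether Thm.~\ref{T:main} can be used in a similar way.

\section{Preliminaries}

In this section we fix conventions and state the results which we quote.

\subsection{Schubert varieties}\label{ss:lie}
Let $W$ be the Weyl group, $W_P$ that of $P$, and $W^P$ the set of minimal
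length representatives of $W/W_P$. Let $\pi:G/B\to X$ be the projection and
$N=\dim X$. For a $B$-module $M$ put $\cL(M)=G\times^BM$. The line bundle
$L_\lambda=\cL(\C_{-\lambda})$ is nef exactly when $\lambda$ is dominant,
and $\omega_{G/B}=L_{-2\rho}$. For $w\in W^P$ let $X(w)=\overline{BwP/P}$,
let $\partial X(w)$ be the complement of the open cell, and let
$\cI_w\subset\cO_{X(w)}$ be its ideal. We use $\cC^\vee$ for the derived
dual of a complex.

Choose a reduced word $w=s_{i_1}\cdots s_{i_l}$ for each $w\in W$. Let
$\wt Z_w$ be the smooth variety of tuples $(x_0,\dots,x_l)$ in
$(G/B)^{l+1}$ such that $x_{j-1}$ and $x_j$ have the same image in
$G/P_{i_j}$, where $P_i$ is the minimal parabolic subgroup. It has
projections $p=x_0$ and $m=x_l$, and a simple normal crossing divisor
$\wt E_w=\bigcup_j\{x_{j-1}=x_j\}$. The Bott--Samelson variety is
$Z_w=p^{-1}(eB)$, with boundary $E_w=\wt E_w\cap Z_w$. The fibres of $m$
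are Bott--Samelson varieties for the reversed word. Put
$\tau_w=\pi\circ m:Z_w\to X$. The following facts are standard; see
\cite[Ch.~2, 3]{BK}, \cite{BL} and \cite[Lemma 5.1]{BCMP26}.
\begin{itemize}
\item[(S1)] For $w\in W^P$, the map $\tau_w$ is an isomorphism over the
open cell of $X(w)$, and $R\tau_{w*}\cO=\cO_{X(w)}$,
$R\tau_{w*}\cO(-E_w)=\cI_w$.
\item[(S2)] $E_w$ is the support of an effective ample divisor on $Z_w$.
\item[(S3)] $\omega_{Z_w}(E_w)\simeq m^*L_{-\rho}\otimes\C_{-\rho}$,
$B$-equivariantly. For $\lambda$ dominant, $m^*L_\lambda$ has no higher
cohomology on $Z_w$.
\item[(S4)] Scheme-theoretic intersections of unions of $B$-stable Schubert
varieties are reduced.
\item[(S5)] $\chi([\cI_w]\cdot\cO^v)=\delta_{v,w}$. Hence the diagonal of
$X\times X$ has class $\sum_w[\cI_w]\boxtimes\cO^w$.
\end{itemize}
In particular $Y(w)$ has rational singularities, and
\begin{equation}\label{E:dualO}
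\Omega^w=\cO_{Y(w)}^\vee[\ell(w)],\qquad
[\Omega^w]=(-1)^{\ell(w)}(\cO^w)^\vee .
\end{equation}

\subsection{Filtrations of $B$-modules}\label{ss:Bmod}
Let $\Lambda$ be the weight lattice. We identify $K_G(G/B)$ with
$\Z[\Lambda]$ by $[L_\lambda]=e^\lambda$, and we call $[\cL(M)]$ the class
of $M$. Then $K_G(X)=\Z[\Lambda]^{W_P}$. For $\mu=w\lambda$ as in the
introduction, let $J_\mu=H^0(X_B(w),L_\lambda)$ and let
$Q_\mu\subset J_\mu$ consist of the sections vanishing on the boundary. By
(S1) and (S3),
\begin{equation}\label{E:M}
M_\mu=H^0(Z_w,\omega_{Z_w}\otimes m^*L_{\lambda+\rho})
     =Q_\mu\otimes\C_{-\rho}.
\end{equation}
Let $\partial_if=(f-e^{-\alpha_i}s_if)/(1-e^{-\alpha_i})$ be the Demazure
operator. The class of $Q_\mu$ is the Demazure atom
$A_\mu=(\partial_{i_1}-1)\cdots(\partial_{i_l}-1)e^\lambda$. The atoms form
a basis of $\Z[\Lambda]$, and
\begin{equation}\label{E:atom}
\partial_iA_\mu=\begin{cases}
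A_\mu+A_{s_i\mu}&\text{if }(\mu,\alpha_i^\vee)>0,\\
A_\mu&\text{if }(\mu,\alpha_i^\vee)=0,\\
0&\text{if }(\mu,\alpha_i^\vee)<0.\end{cases}
\end{equation}

\begin{thm}[van der Kallen \cite{vdK}; see also \cite{SvdK}]\label{T:vdK}
A finite-dimensional $B$-module $M$ has a filtration with quotients among
the $Q_\mu$ if and only if $H^i(B,M\otimes J_\nu)=0$ for all
$\nu\in\Lambda$ and $i>0$.
\end{thm}

Recall that $H^i(B,M)=H^i(G/B,\cL(M))^G$ over $\C$.

\subsection{General translates and vanishing}
By an \emph{orbifold} we mean a smooth proper Deligne--Mumford stack with
projective coarse space. It may be disconnected and may have generic
stabilizers. Serre and Grothendieck duality hold in this setting \cite{Ni}.

\begin{lemma}\label{L:general}
Let $h:\cW\to X$ be a morphism from an orbifold.

(a) If $\cE$ is a coherent sheaf on $X$, then $Lh_g^*\cE=h_g^*\cE$ for
general $g$.

(b) Let $\sigma:Z\to X$ be a morphism from a smooth projective variety. Let
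$F\subset\cW$, $E\subset Z$ be normal crossing divisors and $U\subset\cW$,
$U'\subset Z$ dense open sets. For general $g$ the maps $h_g$ and $\sigma$
are Tor-independent, and their fibre product $\cW'$ is an orbifold whose
canonical bundle is the product of the pull-backs of $\omega_\cW$,
$\omega_Z$ and $\omega_X^{-1}$. Moreover $F+E$ pulls back to a normal
crossing divisor, and $U\times_XU'$ is dense in $\cW'$.
\end{lemma}

\begin{proof}
The map $G\times\cW\to X$ is smooth. The derived pull-back of $\cE$ is
therefore a sheaf, and it is flat over a dense open subset of $G$. This
proves (a), as in \cite{MS}. Part (b) is Kleiman's transversality theorem,
applied on an \'etale atlas to the strata of $F$ and $E$ and to the
complements of $U$ and $U'$.
\end{proof}

We call a pair $(\cW,F)$ \emph{admissible} if $\cW$ is an orbifold and $F$
is a normal crossing divisor which is the support of an effective divisor
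$\Delta$ with $\cO(\Delta)\simeq\varphi^*\cO(1)$, for some morphism
$\varphi:\cW\to\P^r$ that is quasi-finite on a dense open set. By (S2), the
pair $(Z_w,E_w)$ is admissible.

\begin{lemma}\label{L:KV}
If $(\cW,F)$ is admissible, then $H^i(\cW,\omega_\cW(F))=0$ for $i>0$.
\end{lemma}

\begin{proof}
We use the following form of the Kawamata--Viehweg theorem
\cite[Prop.~4.3]{BCMP26}, which comes from \cite[Thm.~2.70]{KM}. Let $V$ be
a $\Q$-factorial projective klt variety and $\bar F$ a reduced divisor such
that $(V,\bar F)$ is log canonical. If $\bar F$ is the support of an
effective, nef and big $\Q$-divisor, then $H^i(V,\cO(-\bar F))=0$ for
$i<\dim V$.

Assume that $\cW$ is connected. Let $V$ be its coarse space and $\bar F$
the image of $F$. Locally $(V,\bar F)$ is a finite quotient of a normal
crossing pair, so the conditions on singularities hold by
\cite[Prop.~5.20]{KM}. The divisor $\Delta$ descends to a nef and big
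$\Q$-divisor with support $\bar F$. The direct image to $V$ is exact and
takes $\cO(-F)$ to $\cO(-\bar F)$. Serre duality on $\cW$ gives the result.
\end{proof}

\subsection{Stable maps}\label{ss:stable}
We refer to \cite{FP} for the following. The stack $\cM=\Mb_{0,n+1}(X,d)$
is an orbifold of dimension $N+|d|+n-2$, and it is smooth over the stack of
prestable curves. Thus the smoothing parameters of the nodes of a stable
map are part of a system of local coordinates. The smoothing parameter of a
node of the stabilized curve pulls back under $\st$ to the product of the
parameters of the nodes which induce the same partition of the markings.
The divisor $D$ is defined by the product of the parameters of the nodes
which separate $0$ from the other markings. The map $\st$ is flat. If $t$
is a smooth curve, the fibre $\cM_t$ is an orbifold, $D\cap\cM_t$ has
normal crossings, and the maps with irreducible domain are dense in
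$\cM_t$. Each $\ev_i$ is smooth, by homogeneity.

For $n=2$ and $a,b$ in $K(X)$ or $K_T(X)$, the quantum product is given by
\begin{equation}\label{E:product}
(a\circ b)_d=\ev_{0*}\bigl([\cO(-D)]\cdot\ev_1^*a\cdot\ev_2^*b\bigr);
\end{equation}
see \cite[Rmk.~5.3]{BM} and \cite[Prop.~2.2]{BCMP26}. This formula
preserves $K_G(X)\subset K_T(X)$ and defines $\QK_G(X)$. For given $a$ and
$b$ only finitely many degrees contribute \cite{ACT}.

\section{Kodaira sheaves}

In this section we prove Thm.~\ref{T:class}. We also obtain a finite test
which decides whether a complex is a Kodaira sheaf.

\subsection{Acyclicity}
Let $h:\cW\to X$ be a morphism from an orbifold and $L$ a line bundle on
$\cW$. We say that $\cC\in D^b(X)$ is \emph{acyclic for $(\cW,h,L)$} if
$R\Gamma(\cW,L\otimes Lh_g^*\cC)$ is concentrated in degree $0$ for general
$g$. These complexes are the fibres of a perfect complex on $G$, so it is
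enough to find one such $g$. For a sheaf, Lemma~\ref{L:general}(a) shows
that only the positive degrees need to be checked.

\begin{lemma}\label{L:open}
If $\cE$ degenerates to a sheaf which is acyclic for $(\cW,h,L)$, then so
is $\cE$.
\end{lemma}

\begin{proof}
Consider one flat family $\cE_t$. The pairs $(g,t)$ for which
$R\Gamma(\cW,L\otimes Lh_g^*\cE_t)$ is concentrated in degree $0$ form an
open subset of $G\times\A^1$. If this set meets $t=0$, then it contains a
point with $t\ne0$.
\end{proof}

\begin{lemma}\label{L:omega}
Each $\Omega^w$ is a Kodaira sheaf. It is also acyclic for
$(\cW,h,\omega_\cW(F))$, for every admissible pair $(\cW,F)$ and every
$h:\cW\to X$.
\end{lemma}

\begin{proof}
Let $\sigma:Z\to Y(w)$ be a Bott--Samelson resolution, so that
$\Omega^w=R\sigma_*\omega_Z\otimes\omega_X^{-1}$. Form the fibre product
$\cW'$ of Lemma~\ref{L:general}(b). For any line bundle $L$ on $\cW$, base
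change gives
\[ R\Gamma(\cW,\omega_\cW\otimes L\otimes Lh_g^*\Omega^w)
   =R\Gamma(\cW',\omega_{\cW'}\otimes L). \]
The map $\cW'\to\cW$ is an immersion on a dense open set, and for general
$g$ the inverse image of any prescribed dense open subset of $\cW$ is
dense. If $\cW$ is a variety and $L$ is ample, it follows that $L$ is nef
and big on each component of $\cW'$, and the Kawamata--Viehweg theorem
applies. If $L=\cO(F)$, it follows that $\cW'$ together with the pull-back
of $F$ is admissible, and Lemma~\ref{L:KV} applies.
\end{proof}

\begin{lemma}\label{L:cover}
Let $\cE$ be a Kodaira sheaf and $f:Z\to X$ a morphism from a smooth
projective variety. Let $\Theta$ be an ample $\Q$-divisor on $Z$ whose
fractional part has simple normal crossing support. Then $\cE$ is acyclic
for $(Z,f,\omega_Z(\lceil\Theta\rceil))$.
\end{lemma}

\begin{proof}
Kawamata's covering theorem \cite[Thm.~1-1-1]{KMM} gives a finite flat
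cover $\eta:Z'\to Z$, with $Z'$ smooth, such that $\eta^*\Theta$ is
integral and $\omega_Z(\lceil\Theta\rceil)$ is a direct summand of
$\eta_*\omega_{Z'}(\eta^*\Theta)$. Apply Defn.~\ref{D:kod} to $f\circ\eta$
and use the projection formula.
\end{proof}

\subsection{Degenerating the diagonal}\label{ss:diag}
For $\cC\in D^b(X)$ and $w\in W^P$ put
\[ T_w(\cC)=R\Gamma\bigl(Z_w,\,\omega_{Z_w}(E_w)\otimes
   L\tau_w^*\cC\bigr). \]

\begin{prop}\label{P:degen}
Assume that $T_w(\cC)$ is concentrated in degree $0$ for every $w\in W^P$.
Then $\cC$ is a sheaf, and it degenerates to
$\bigoplus_wT_w(\cC)\otimes\Omega^w$.
\end{prop}

\begin{proof}
Fix a regular dominant cocharacter $\gamma$ of $T$. Let
$\cX\subset X\times X\times\A^1$ be the closure of
$\{(x,\gamma(t)x,t):t\ne0\}$. It is integral, hence flat over $\A^1$. We
recall the description of its special fibre $\cX_0$ from \cite{Br,BL}.

The fixed point $wP$ has a $T$-stable neighborhood $V^+\times V^-$, where
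$V^+$ and $V^-$ are the open cells of $X(w)$ and $Y(w)$. Here $\gamma$ acts
linearly, with positive weights on $V^+$ and negative weights on $V^-$. For
$x=(a,\gamma(t)^{-1}b)$, the point $(x,\gamma(t)x)$ tends to
$((a,0),(0,b))$. Hence $\cX_0$ contains $X(w)\times Y(w)$.

List $W^P$ as $w_1,\dots,w_r$ by weakly increasing length, and let $\cX^j$
be the reduced union of the $X(w_i)\times Y(w_i)$ with $i\le j$. The
intersection of $X(w_j)\times Y(w_j)$ with $\cX^{j-1}$ is
$\partial X(w_j)\times Y(w_j)$. It is reduced by (S4), applied to the Borel
subgroup $B\times B^-$ of $G\times G$. This gives exact sequences
\begin{equation}\label{E:diag}
0\to\cI_{w_j}\boxtimes\cO_{Y(w_j)}\to\cO_{\cX^j}\to\cO_{\cX^{j-1}}\to0 .
\end{equation}
By (S5), $\cX^r$ has the Hilbert polynomial of the diagonal. Since it is
contained in $\cX_0$, the two schemes are equal.

Now consider the complexes
\[ \cK=\cO_\cX^\vee\otimes pr_1^*\omega_X[N],\qquad
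   \cF=R\,pr_{23*}(\cK\otimes^Lpr_1^*\cC)\in D^b(X\times\A^1). \]
Their formation commutes with derived restriction to the points of $\A^1$.
Over $t\ne0$ the variety $\cX$ is a graph and $\cK$ is its structure sheaf.
There $\cF$ is the pull-back of $\cC$ by the smooth surjection
$(y,t)\mapsto\gamma(t)^{-1}y$. At $t=0$ we dualize \eqref{E:diag}. By (S1),
\eqref{E:dualO} and Grothendieck duality, $\cK_0$ is an iterated extension
of the complexes $R\tau_{w*}\omega_{Z_w}(E_w)\boxtimes\Omega^w$. Therefore
$\cF_0$ is an iterated extension of the complexes
$T_w(\cC)\otimes\Omega^w$. By hypothesis it is a sheaf, filtered with these
quotients.

Multiplication by $t$ gives a triangle $\cF\to\cF\to\cF_0$. For $i\ne0$ it
shows that $\mathcal H^i(\cF)=t\,\mathcal H^i(\cF)$, so the support of
$\mathcal H^i(\cF)$ misses $X\times\{0\}$. As $X$ is proper, the support
also misses $X\times\{t\}$ for some $t\ne0$. Thus $\mathcal H^i(\cC)=0$,
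and then $\mathcal H^i(\cF)=0$. The same triangle shows that the sheaf
$\cF$ has no $t$-torsion, so it is flat over $\A^1$. Hence $\cC$
degenerates to $\cF_0$. The Rees construction degenerates $\cF_0$ to its
associated graded sheaf.
\end{proof}

The next theorem contains Thm.~\ref{T:class}(a).

\begin{thm}\label{T:criterion}
For $\cC\in D^b(X)$ the following are equivalent.
\begin{enumerate}
\item $\cC$ is a Kodaira sheaf.
\item There is $g\in G$ such that $T_w(g^*\cC)$ is concentrated in degree
$0$ for all $w\in W^P$.
\item $\cC$ is a sheaf which degenerates to a direct sum of sheaves
$\Omega^w$.
\item $\cC$ is acyclic for $(\cW,h,\omega_\cW(F))$, for every admissible
pair $(\cW,F)$ and every $h:\cW\to X$.
\end{enumerate}
\end{thm}

\begin{proof}
Statement (1) implies (2) by Lemma~\ref{L:cover}, taking for $\Theta$ a
small multiple of the divisor in (S2). Prop.~\ref{P:degen} shows that (2)
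implies (3). Lemmas \ref{L:open} and \ref{L:omega} show that (3) implies
both (1) and (4). Finally, (4) implies (2) because the pairs $(Z_w,E_w)$
are admissible.
\end{proof}

We record four consequences of condition (2). Kodaira sheaves are closed
under extensions and direct summands. Being a Kodaira sheaf is an open
condition in a family of complexes. An exterior product of Kodaira sheaves
is a Kodaira sheaf on the product of the flag manifolds, by the K\"unneth
formula. Lastly, $\cE$ is a Kodaira sheaf on $X$ if $\pi^*\cE$ is one on
$G/B$; the converse holds by definition.

\subsection{Homogeneous bundles}

\begin{proof}[Proof of Thm.~\ref{T:class}(b)]
By the last remark we may assume that $X=G/B$. No translation is needed in
Defn.~\ref{D:kod} or in Lemma~\ref{L:cover} when the sheaf is homogeneous.

We first show that $\cL(M_\mu)$ is a Kodaira sheaf. Let $\mu=w\lambda$. The
bundle $m^*L_{\lambda+\rho}$ is nef and big on $Z_w$, so the line bundle in
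\eqref{E:M} has no higher cohomology. Given $f:Z\to G/B$ and $A$ ample, let
$Z'$ be the fibre product of $f$ and $p:\wt Z_w\to G/B$. It is a bundle
over $Z$ with fibre $Z_w$, and
\[ H^i(Z,\omega_Z\otimes A\otimes f^*\cL(M_\mu))
  =H^i(Z',\omega_{Z'}\otimes A\otimes m^*L_{\lambda+\rho}). \]
The map $Z'\to Z\times G/B$ defined by $m$ is birational onto its image.
Hence $A\otimes m^*L_{\lambda+\rho}$ is nef and big, and these groups
vanish for $i>0$. Since Kodaira sheaves are closed under extensions, this
proves one implication.

Conversely, let $\cL(M)$ be a Kodaira sheaf, and let $\nu=w\lambda$. By
(S3),
\[ Rp_*\bigl(\omega_{\wt Z_w}(\wt E_w)\otimes m^*L_{\lambda+\rho}\bigr)
  =\omega_{G/B}\otimes\cL(J_\nu\otimes\C_{-\rho})
  =\cL(J_\nu\otimes\C_\rho). \]
Apply (S2) to the reversed word. This gives an effective divisor $\Delta$
with support $\wt E_w$ which is ample on the fibres of $m$. For small
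rational $\varepsilon>0$, the class
$\varepsilon\Delta+m^*L_{\lambda+\rho}$ is ample. By Lemma~\ref{L:cover},
\[ H^i\bigl(G/B,\cL(M\otimes\C_\rho\otimes J_\nu)\bigr)
 =H^i\bigl(\wt Z_w,\omega_{\wt Z_w}(\wt E_w)\otimes
   m^*L_{\lambda+\rho}\otimes p^*\cL(M)\bigr)=0 \]
for $i>0$. Taking $G$-invariants and using Thm.~\ref{T:vdK}, we find that
$M\otimes\C_\rho$ is filtered by modules $Q_\mu$. By \eqref{E:M}, $M$ is
filtered by modules $M_\mu$.
\end{proof}

\section{Direct images from spaces of stable maps}

We now prove Thm.~\ref{T:main}. The case when $t$ is a smooth curve follows
from a general statement about correspondences. Singular curves are then
handled by factorization and induction on $n$.

\subsection{Correspondences which preserve Kodaira sheaves}

\begin{prop}\label{P:corr}
Let $X'=G'/P'$ be a second flag manifold. Let $\cY$ be an orbifold with a
normal crossing divisor $D$ and morphisms $e:\cY\to X$ and $h:\cY\to X'$.
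Assume that there are an effective divisor $\Delta$ with support $D$, an
ample line bundle $H$ on $X$, and a morphism $\varphi:\cY\to\P^r$ which is
quasi-finite on a dense open set, such that
\[ \cO(\Delta)\otimes e^*H\simeq\varphi^*\cO(1). \]
If $\cE$ is a Kodaira sheaf on $X'$, then for general $g\in G'$ the complex
\[ \cC=Re_*\bigl(\omega_\cY(D)\otimes Lh_g^*\cE\bigr)\otimes\omega_X^{-1} \]
is a Kodaira sheaf on $X$.
\end{prop}

\begin{proof}
Choose a general $k\in G$. For $w\in W^P$ let $\cW_w$ be the fibre product
of $e$ and $k\circ\tau_w$, and let $F_w$ be the pull-back of $D+E_w$. By
Lemma~\ref{L:general}(b) and base change,
\[ T_w(k^*\cC)=R\Gamma\bigl(\cW_w,\,\omega_{\cW_w}(F_w)\otimes
   Lh_g^*\cE\bigr) \]
for every $g$, where $h$ now denotes the induced map on $\cW_w$.

By (S2) there is an effective divisor $\Theta$ with support $E_w$ such that
$A=\cO(\Theta)\otimes\tau_w^*H^{-1}$ is very ample. On $\cW_w$ the bundles
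$e^*H$ and $\tau_w^*H$ are isomorphic, so
\[ \cO(\Delta+\Theta)\simeq\varphi^*\cO(1)\otimes A . \]
The map $\cW_w\to\P^r\times Z_w$ is quasi-finite on a dense open set, again
by Lemma~\ref{L:general}(b). Hence $(\cW_w,F_w)$ is admissible. Condition
(4) of Thm.~\ref{T:criterion} holds for $\cE$, so for general $g$ all the
$T_w(k^*\cC)$ are concentrated in degree $0$. This is condition (2) for
$\cC$.
\end{proof}

\begin{remark}
Take $X'$ to be a point, $D$ empty, and $\cY$ a resolution of a subvariety
$Y\subset X$ with rational singularities. It follows that $\omega_Y$
degenerates to a direct sum of dualizing sheaves of Schubert varieties.
Passing to classes recovers \cite[Thm.~1]{Br}.
\end{remark}

\subsection{The case of a smooth curve}
The following is the construction of \cite[\S3]{BCMP26}, with any number of
markings.

\begin{lemma}\label{L:quasi}
Let $t\in\Mb_{0,n+1}$ be a smooth curve. Then $\cY=\cM_t$, with the divisor
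$D\cap\cM_t$ and the map $e=\ev_0$, satisfies the hypothesis of
Prop.~\ref{P:corr}.
\end{lemma}

\begin{proof}
Write $t=(\P^1;z_0,\dots,z_n)$. Embed $X$ in $\P(V)$ by a very ample bundle
$H$, and let $a=\int_dc_1(H)$. Stabilization maps the domain of each point
of $\cM_t$ to $\P^1$ with degree one. So $\cM_t$ maps to the space of
stable maps to $\P^1\times\P(V)$ of bidegree $(1,a)$. Givental's Main Lemma
\cite[\S11]{G96} then gives a morphism
\[ \varphi:\cM_t\to\P\bigl(H^0(\P^1,\cO(a))\otimes V\bigr). \]
Its value on a stable map is the tuple of polynomials defining the map on
the main component $\P^1$, multiplied by a common factor. This factor
vanishes at each point where a tree is attached, to order equal to the
degree of the tree. In particular $\varphi$ is injective on the dense set
of maps with irreducible domain.

Evaluation at $z_0$ gives a homomorphism
$\varphi^*\cO(-1)\to V\otimes\cO$. On the same dense set, and therefore
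everywhere, it takes values in the subbundle $\ev_0^*H^{-1}$. Let $\Delta$
be the divisor of zeros of $\varphi^*\cO(-1)\to\ev_0^*H^{-1}$. Then
$\cO(\Delta)\otimes\ev_0^*H\simeq\varphi^*\cO(1)$. A map lies in $\Delta$
exactly when a tree of positive degree is attached at $z_0$. A tree
attached there carries only the marking $0$, so its degree is positive by
stability. Thus $\Delta$ has support $D\cap\cM_t$.
\end{proof}

\subsection{Boundary divisors}\label{ss:bdry}
Let $J\subset I$ be as in Thm.~\ref{T:main}(b), and let
\[ \delta=\Mb_{0,J\cup\{*\}}\times
   \Mb_{0,(I\setminus J)\cup\{\bullet,0\}} \]
be the corresponding boundary divisor. For $d=d'+d''$ put
\[ \cM'=\Mb_{0,J\cup\{*\}}(X,d'),\qquad
   \cM''=\Mb_{0,(I\setminus J)\cup\{\bullet,0\}}(X,d''). \]
Define $D',\omega'$ on $\cM'$ and $D'',\omega''$ on $\cM''$ as in the
introduction, the distinguished markings being $*$ and $0$. The complex
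$\cV_{d''}(\cV_{d'}(\cE_J),\cE_{I\setminus J})$ on $X\times\delta$ is given
by formula \eqref{E:V} on $\cM''$, with $\cV_{d'}(\cE_J)$ inserted at
$\bullet$ and with the first factor of $\delta$ as a space of parameters.

\begin{prop}\label{P:fact}
For any $\cE_1,\dots,\cE_n\in D^b(X)$, the derived restriction of
$\cV_d(\cE_I)$ to $X\times\delta$ is an iterated extension of the complexes
$\cV_{d''}(\cV_{d'}(\cE_J),\cE_{I\setminus J})$, one for each decomposition
$d=d'+d''$. If the $\cE_i$ are equivariant, then so are the extensions.
\end{prop}

\begin{proof}
By \S\ref{ss:stable}, $S=\st^{-1}(\delta)$ is a reduced normal crossing
divisor. On a stable map in $S$, the nodes which separate $J$ from the
remaining markings form a chain. Label each of them by the degree of the
part of the curve on the side of $J$. The part between two consecutive
nodes has no markings, so it has nonzero degree. Hence the labels increase
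strictly along the chain.

It follows that $S$ is the union of the smooth divisors
$S^{d'}=\cM'\times_X\cM''$, where $S^{d'}$ is the locus of maps with a node
labelled $d'$. Choose a total order on degrees which refines the usual
partial order. A point of $S^{d'}$ lies on an earlier divisor exactly when
its part in $\cM'$ has a node separating $*$ from $J$. So the union of the
earlier divisors cuts out the pull-back of $D'$ on $S^{d'}$. The
restriction of $D$ to $S^{d'}$ is the pull-back of $D''$, because
$I\setminus J$ is not empty.

Write $S^{<d'}$ and $S^{\le d'}$ for the partial unions. Adjunction gives
exact sequences
\[ 0\to\omega_{S^{<d'}}\to\omega_{S^{\le d'}}\to\omega_{S^{d'}}(D')\to0 .\]
It also gives
$\omega|_S=\omega_S\otimes\ev_0^*\omega_X^{-1}\otimes
\st^*\omega_\delta^{-1}$. Since the evaluation maps are smooth,
$\omega_{S^{d'}}=(\omega_{\cM'}\boxtimes\omega_{\cM''})\otimes
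\ev_\bullet^*\omega_X^{-1}$. Therefore $\omega(D)|_S$ has an equivariant
filtration whose quotients are the line bundles
\[ \omega'(D')\boxtimes\omega''(D'')\quad\text{on }\cM'\times_X\cM'' . \]
Tensor with the pull-backs of the $\cE_i$ and push forward to
$X\times\delta$. As $\st$ is flat, the total term becomes the derived
restriction of $\cV_d(\cE_I)$. For each quotient, push forward first to
$\Mb_{0,J\cup\{*\}}\times\cM''$. Flat base change along $\ev_\bullet$ and
the projection formula identify the result with the required complex.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{T:main}]
We begin with the first assertion of (d), which we prove by induction on
$n$. By openness it is enough to find one suitable tuple $(g_i)$. If $t$ is
smooth, in particular if $n=2$, base change gives
\[ \cV_{d,t}(\cE_I)=R\ev_{0*}\bigl(\omega_{\cM_t}(D)\otimes
  Lh^*(\cE_1\boxtimes\cdots\boxtimes\cE_n)\bigr)\otimes\omega_X^{-1}, \]
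where $h=(\ev_1,\dots,\ev_n)$. The assertion follows from
Lemma~\ref{L:quasi} and from Prop.~\ref{P:corr} with $X'=X^n$.

Otherwise $t=(t',t'')$ lies on a boundary divisor $\delta$. By induction we
can translate the $\cE_j$, $j\in J$, so that $\cV_{d',t'}(\cE_J)$ is a
Kodaira sheaf for all $d'\le d$. Translating all these $\cE_j$ by one more
element of $G$ translates $\cV_{d',t'}(\cE_J)$ by that element. Using
induction again, we can therefore arrange that all the complexes
$\cV_{d'',t''}(\cV_{d',t'}(\cE_J),\cE_{I\setminus J})$ are Kodaira sheaves.
By Prop.~\ref{P:fact}, so is $\cV_{d,t}(\cE_I)$.

Now let the $\cE_i$ be homogeneous. Translations do not change them, so
$\cV_{d,t}(\cE_I)$ is a Kodaira sheaf for every $t$. It is $G$-equivariant,
hence locally free. The derived fibre of $\cV_d(\cE_I)$ at every point of
$X\times\Mb_{0,n+1}$ is thus concentrated in degree $0$, and $\cV_d(\cE_I)$
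is a vector bundle. A distinguished triangle of vector bundles is a short
exact sequence, and (a) follows. The complexes in Prop.~\ref{P:fact} are
vector bundles for the same reason, which proves (b).

It remains to compute classes. For $n=2$ the map $\ev_0$ has relative
dimension $|d|$, and Grothendieck duality gives
\[ (\cE_1*_d\cE_2)^\vee=R\ev_{0*}\bigl(\cO(-D)\otimes
   L\ev_1^*\cE_1^\vee\otimes^LL\ev_2^*\cE_2^\vee\bigr)[\,|d|\,]. \]
The identity in (c) is then \eqref{E:product}. For larger $n$, the Euler
pairing of $[\cV_{d,t}]$ with any class is independent of $t$, also
$T$-equivariantly when the $\cE_i$ are homogeneous. Hence $[\cV_{d,t}]$ is
independent of $t$. Choose $t$ on a boundary divisor and apply
Prop.~\ref{P:fact} and induction. This proves (c) and the rest of (d).
\end{proof}

\section{Applications to quantum K-theory}

\subsection{A positive basis of $\QK_G(X)$}

\begin{proof}[Proof of Cor.~\ref{C:basis}]
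An element $e^\rho f$ of $\Z[\Lambda]$ is invariant under $s_i$ if and only
if $\partial_if=0$. By \eqref{E:atom}, the kernel of $\partial_i$ is
spanned by the atoms $A_\mu$ with $(\mu,\alpha_i^\vee)<0$. Hence the
classes $e^\rho A_\mu$ with $\mu\in\Lambda_P$ form a basis of
$\Z[\Lambda]^{W_P}$, and so do their duals. The module
$M_{-\rho}=H^0(G/B,\cO)$ is trivial, so $\beta_{-\rho}=1$.

Let $\mu=w\lambda\in\Lambda_P$. Then $s_iw<w$ for every simple reflection
$s_i\in W_P$, so $X_B(w)$ is stable under $P$. Therefore $M_\mu$ is a
$P$-module. By Thm.~\ref{T:class}(b), $\cB_\mu=G\times^PM_\mu$ is a
homogeneous Kodaira bundle, and $\beta_\mu=[\cB_\mu]^\vee$.

By Thm.~\ref{T:main}(a), $\cB_\mu*_d\cB_\nu$ is a homogeneous Kodaira
bundle. Its fibre over the base point has a filtration with quotients among
the $M_\kappa$. Let $m_{\mu,\nu}^{\kappa,d}$ be the number of quotients
isomorphic to $M_\kappa$. The class of the bundle is $W_P$-invariant, so
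this number is zero unless $\kappa\in\Lambda_P$. Thm.~\ref{T:main}(c) gives
the stated expansion.
\end{proof}

\begin{remark}
Let $X=\P^1$, let $L=[\cO(1)]$, and let $V_a$ be the class of the
irreducible representation of $\mathrm{SL}_2$ of dimension $a+1$, with
$V_{-1}=0$. The basis consists of the $V_a$ with $a\ge0$ and the $L^{-a}$
with $a\ge1$. The formula of \cite{LM} for lines says that the coefficient
of $q$ in $x\circ y$ is $\partial(x)\partial(y)-\partial(xy)$. For
$a,b\ge1$ this gives
\[ (L^{-a}\circ L^{-b})_1=V_{a-2}V_{b-2}+V_{a+b-2}=V_{a-1}V_{b-1}, \]
which is a non-negative combination of basis elements, as predicted.
\end{remark}

\subsection{Products of Schubert classes}\label{ss:schubertapp}

\begin{proof}[Proof of Cor.~\ref{C:schubert}]
The pairs $(g_1,g_2)$ for which $g_1^*\Omega^u*_dg_2^*\Omega^v$ is a
Kodaira sheaf form a dense open subset of $G\times G$, by
Lemma~\ref{L:omega} and Thm.~\ref{T:main}(d). This set is stable under
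$B^-\times B^-$ on the left and under the diagonal $G$ on the right. The
double coset of $(w_0,1)$ is dense, so $\cN$ is a Kodaira sheaf. By
Thm.~\ref{T:class}(a) it degenerates to a sum
$\bigoplus(\Omega^w)^{\oplus a_w}$. Degeneration preserves classes in
$K(X)$, so \eqref{E:dualO} and Thm.~\ref{T:main}(d) give the stated values
of $a_w$.

Let $\cY$ be the fibre product of
$(\ev_1,\ev_2):\Mb_{0,3}(X,d)\to X\times X$ with Bott--Samelson resolutions
of $w_0Y(u)$ and $Y(v)$. These resolutions are equivariant for opposite
Borel subgroups, so the same double coset argument shows that the
conclusions of Lemma~\ref{L:general}(b) hold. Thus $\cY$ is an orbifold,
birational to the two-point Gromov--Witten variety. The latter is empty or
irreducible \cite[Cor.~3.3]{BCMP13}, and so the same is true of $\cY$. Base
change gives
\[ \cN\otimes\omega_X=R\ev_{0*}\,\omega_\cY(D). \]
Since $\cN$ is a sheaf, it is the direct image of a line bundle under the
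surjection $\cY\to\Gamma_d(u,v)$. It is therefore torsion-free on
$\Gamma_d(u,v)$.

Assume that $\cY$ is not empty, and let $F$ be a general fibre of this
surjection. The rank of $\cN$ on $\Gamma_d(u,v)$ is
\[ r=\dim H^0\bigl(F,\omega_F(D\cap F)\bigr). \]
If $r=0$ then $\cN=0$, and $(\cO^u\circ\cO^v)_d=0$. Otherwise the part of
lowest codimension of $[\cN]^\vee$ is
$(-1)^{\codim\Gamma_d(u,v)}\,r\,[\Gamma_d(u,v)]$. We have
\[ \dim F=|d|-\ell(u)-\ell(v)+\codim\Gamma_d(u,v). \]
Hence the part of lowest codimension of $(\cO^u\circ\cO^v)_d$ is
$(-1)^{\dim F}\,r\,[\Gamma_d(u,v)]$.
\end{proof}

\subsection{The big quantum K-ring}
Let $\cM_{d,k}=\Mb_{0,k+3}(X,d)$, with markings $0,1,2$ and $k$ additional
markings $3,\dots,k+2$. Let $D\subset\cM_{d,k}$ now be the reduced divisor
of maps having a node which separates $0$ from both $1$ and $2$. For a
formal class $\tau$, write
$\langle\!\langle c_1,\dots,c_s\rangle\!\rangle$ for the sum over $d$ and
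$k$ of $q^d/k!$ times the equivariant K-theoretic Gromov--Witten invariant
of degree $d$ with insertions $c_1,\dots,c_s$ and $k$ copies of $\tau$.
Unstable terms are omitted. The big product of \cite{G00,Lee} is
characterized by
\[ \chi\bigl((a\circ_\tau b)\cdot c\bigr)
   +\langle\!\langle a\circ_\tau b,c\rangle\!\rangle
   =\langle\!\langle a,b,c\rangle\!\rangle
   \qquad\text{for all }c\in K_T(X). \]

\begin{thm}\label{T:big}
(a) If $\cE_1,\dots,\cE_{k+2}$ are homogeneous Kodaira bundles, then so is
\[ R\ev_{0*}\Bigl(\omega_{\cM_{d,k}}(D)\otimes
   \bigotimes_{i=1}^{k+2}\ev_i^*\cE_i\Bigr)\otimes\omega_X^{-1}. \]

(b) Let $\tau=-\sum_{\sigma\in\Lambda_P}t_\sigma\beta_\sigma$, where the
$t_\sigma$ are formal variables. Then the coefficient of
$(-1)^{|d|}q^d\beta_\kappa$ in $\beta_\mu\circ_\tau\beta_\nu$ is a power
series in the $t_\sigma$ with non-negative coefficients.
\end{thm}

\begin{proof}
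Stabilizing with respect to the markings $0,1,2$ maps each domain onto a
fixed curve $(\P^1;z_0,z_1,z_2)$. Each additional marking $j$ thus gives a
morphism $\zeta_j:\cM_{d,k}\to\P^1$. Construct $\varphi$ and $\Delta$ as in
Lemma~\ref{L:quasi}. A map lies in $D$ exactly when a tree is attached at
$z_0$. By stability, such a tree has positive degree or carries an
additional marking. Hence $\Delta'=\Delta+\sum_j\zeta_j^*(z_0)$ has support
$D$. The bundle $\cO(\Delta')\otimes\ev_0^*H$ is the pull-back of
$\cO(1,\dots,1)$ under $(\varphi,\zeta_3,\dots,\zeta_{k+2})$, and this
morphism is injective on maps with irreducible domain. Part (a) follows
from Prop.~\ref{P:corr}.

For (b) we first check that
\begin{equation}\label{E:big}
a\circ_\tau b=\sum_{d,k}\frac{q^d}{k!}\,\ev_{0*}\Bigl([\cO(-D)]\cdot
 \ev_1^*a\cdot\ev_2^*b\cdot\prod_{j\ge3}\ev_j^*\tau\Bigr).
\end{equation}
Label each node which separates $0$ from $1$ and $2$ by the degree and by
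the set of additional markings on the side of $1$ and $2$. As in
\S\ref{ss:bdry}, the labels increase strictly along a chain, and $D$ is the
union of the smooth divisors $\cM'\times_X\cM''$ given by the labels. The
intersection of one of them with the earlier ones is the pull-back of the
divisor $D'$ of $\cM'$. Thus $[\cO]-[\cO(-D)]$ is the sum of the classes
$[\cO_{\cM'\times_X\cM''}(-D')]$. Multiply this equality by the insertions,
take Euler characteristics, and sum over $d$ and $k$. The result says that
the right side of \eqref{E:big} satisfies the defining identity of
$a\circ_\tau b$.

The map $\ev_0:\cM_{d,k}\to X$ has relative dimension $|d|+k$. By duality,
the direct image in \eqref{E:big} with insertions $[\cE_i]^\vee$ equals
$(-1)^{|d|+k}$ times the dual of the class of the bundle in (a). Take the
$\cE_i$ among the bundles $\cB_\sigma$. The $k$ signs coming from $\tau$
cancel $(-1)^k$, and we conclude as in the proof of Cor.~\ref{C:basis}.
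\end{proof}

\end{document}
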